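\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lagrangian squeezing, periods of disk potentials, and the six-dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every product Lagrangian torus in $\C^3$ we determine the balls into which it can be moved by a Hamiltonian diffeomorphism. This computes the Hamiltonian shape invariant of the six-dimensional ball. The answer depends on the arithmetic of the three areas. The obstruction comes from periods of the disk potential: a torus in too small a ball would exhibit a period of quartic K3 surfaces as a period of a family of curves.
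\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Write $s_i=\pi|z_i|^2$ on $\C^n$. We consider the product tori and the open balls
\[
T(a_1,\dots,a_n)=\{s_i=a_i\text{ for all }i\},\qquad B^{2n}(R)=\{s_1+\dots+s_n<R\}.
\]
The \emph{Lagrangian squeezing problem} asks when a Hamiltonian diffeomorphism of $\C^n$ takes such a torus into such a ball. The set of tori for which this is possible is the \emph{Hamiltonian shape invariant} of the ball, a variant of invariants introduced by Sikorav and Eliashberg.

In dimension four the problem was solved by Hind and Opshtein \cite{HO}. For $x\ge1$, the torus $T(1,x)$ can be moved into $B^4(R)$ exactly when $R>\min(1+x,3)$. Other four-dimensional targets are treated by Hind--Zhang \cite{HZ1,HZ2} and Hind--Kerman \cite{HK}.

Much less is known in higher dimensions. Cieliebak and Mohnke \cite{CM} proved that a Lagrangian torus in $B^{2n}(R)$ bounds a disk of positive area at most $R/n$, which settles the case of equal areas. Upper bounds come from Chekanov's classification of product tori \cite{Ch,CS}, and from taking products of four-dimensional embeddings with circles. Starting in dimension six, the classification identifies infinitely many different product tori with each other, so the answer cannot be a simple function of the sizes of the $a_i$. To our knowledge no sharp result covering all product tori has been available above dimension four.

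In this paper we give the complete answer in dimension six.

\subsection{Statement of main results}

Given $a_1,a_2,a_3>0$, put
\[
a:=\min_i a_i,\qquad \Gamma:=\Z(a_1-a)+\Z(a_2-a)+\Z(a_3-a)\subset\R .
\]
If $\Gamma$ is infinite cyclic, let $d>0$ be its generator. If $\Gamma$ is zero or dense, put $d:=0$.

\begin{thm}\label{thm:main}
There is a Hamiltonian diffeomorphism of $\C^3$ taking $T(a_1,a_2,a_3)$ into $B^6(R)$ if and only if
\[
R>3a+\min(a,d).
\]
\end{thm}

The substance of the theorem is the case $d>0$. With $2a$ in place of $3a$, the formula is that of \cite{HO}.

The obstruction rests on an invariance statement, which we formulate in Proposition~\ref{prop:periods}. For any Hamiltonian image of a toric fiber in $\C P^3$ and any compatible almost complex structure, there are a potential $W$, recording classes of Maslov index two, and a density $V$, recording classes of Maslov index zero. Both depend on choices. The constant terms of $W^kV$ do not.

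\begin{rmk}[Relationship with earlier work on periods]
The use of constant terms of powers of a potential comes from mirror symmetry for Fano manifolds. Their invariance under mutation was observed in \cite{ACGK}, and Tonkonog \cite{To} identified them with descendant Gromov--Witten invariants for \emph{monotone} tori. The dependence of the potential on the almost complex structure in the non-monotone case is the wall-crossing of \cite{Au,Fu}. Disk potentials have been applied to shape invariants by Shelukhin--Tonkonog--Vianna \cite{STV}. The feature of the periods that we exploit is the number of variables needed to produce them.
\end{rmk}

\begin{rmk}[Foundations]
The tori of interest are not monotone, and we use Fukaya's cyclic $A_\infty$ algebra of a Lagrangian submanifold \cite{Fu}, whose construction involves virtual techniques. The properties we need are listed in Theorem~\ref{thm:fukaya}. No further analysis of moduli spaces is required.
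\end{rmk}

\begin{rmk}[Higher dimensions]
It is natural to expect the criterion $R>na+\min(a,d)$ in $\C^n$ for all $n$. We do not prove this for $n\geq4$. The dimension is used in Lemma~\ref{lem:xi}, which excludes contributions from classes of negative Maslov index.
\end{rmk}

\subsection{Examples}

\begin{example}
Let $R_{\min}$ denote the threshold in Theorem~\ref{thm:main}. We have:
\[
\begin{array}{c|c|c|c|c|c|c}
(a_1,a_2,a_3)&(1,1,1)&(1,\sqrt2,\sqrt3)&(1,\frac32,\frac32)&(1,\frac32,\frac53)&(1,100,100)&(1,100,\frac{201}{2})\\ \hline
d&0&0&1/2&1/6&99&1/2\\ \hline
R_{\min}&3&3&7/2&19/6&4&7/2
\end{array}
\]
In particular $R_{\min}=3a$ almost everywhere, and $R_{\min}$ is discontinuous at every triple with $d>0$.
\end{example}

\begin{example}
Among the product tori Hamiltonian isotopic to $T(1,1+d,1+d)$, the one lying in the smallest ball is this torus itself, and it requires $R>3+2d$. So for every $d>0$ its optimal position is not a product torus.
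\end{example}

Here is the plan of the proof. Normalize $a=1$, and suppose that $d>0$ and that the torus lies in a ball with $R<3+\min(1,d)$. The area class differs from half the Maslov class by a homomorphism $\delta$ with values in $d\Z$. Positivity of area forces $\delta\ge0$ on every term of $W$ and $V$. The constant terms therefore see only the terms with $\delta=0$, and these form a Laurent polynomial in \emph{two} variables. By invariance the constant terms are those of the three-variable potential of $\C P^3$, and the monodromy theorem shows that this is impossible. The matching embeddings are obtained by suspending four-dimensional ones.

\section{Preliminaries on holomorphic disks}\label{sec:prelim}

In \S\ref{subsec:setup} we place a squeezed torus in a projective space carrying two symplectic forms. In \S\ref{subsec:ainf} we recall the algebraic structures defined by holomorphic disks.

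\subsection{Two symplectic forms on projective space}\label{subsec:setup}

Throughout \S\S\ref{sec:prelim}--\ref{sec:lower} we rescale so that $a=1$, and we suppose that
\[
L:=\phi\bigl(T(a_1,a_2,a_3)\bigr)\subset B^6(R)
\]
for a Hamiltonian diffeomorphism $\phi$. After a cutoff, $\phi$ is generated by a Hamiltonian with compact support in $B^6(R')$, for some $R'>\max(R,a_1+a_2+a_3)$. Compactify $B^6(R')$ to $X=\C P^3$ by adding a hyperplane $P$. The resulting Fubini--Study form $\omega$ gives the line class $\ell$ area $R'$.

Let $J_1$ be the standard complex structure of $X$ and put $J_0:=\phi_*J_1$. These agree near $P$. Choose a path $\{J_t\}_{t\in[0,1]}$ of $\omega$-compatible almost complex structures joining them which is constant near $P$.

The group $H_2(X,L;\Z)$ has basis $\beta_1,\beta_2,\beta_3,\ell$, where $\beta_i$ is the image under $\phi$ of the $i$th coordinate disk. Let $\mu$ be the Maslov index and put $j(\beta):=\beta\cdot P$. Then
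\[
\mu(\beta_i)=2,\quad j(\beta_i)=0,\quad\omega(\beta_i)=a_i,\qquad \mu(\ell)=8,\quad j(\ell)=1 .
\]
A class has zero boundary in $H_1(L)$ exactly when it is a multiple of $\ell$. Define
\[
\delta:H_1(L;\Z)\to\Gamma,\qquad \delta(\partial\beta_i)=a_i-1,
\]
and abbreviate $\delta(\beta):=\delta(\partial\beta)$. The map $\delta$ is onto.

Let $G_t\subset H_2(X,L;\Z)$ be the monoid generated by the classes of $J_t$-holomorphic spheres and of $J_t$-holomorphic disks with boundary on $L$. Let $G$ be the monoid generated by all the $G_t$. By Gromov compactness, $G$ has only finitely many elements below any given $\omega$-area. Since $P$ is holomorphic and disjoint from $L$, we have $j\ge0$ on $G$.

The next lemma is the only place where the small ball enters.

\begin{lemma}\label{lem:area}
Every nonzero $\beta\in G_1$ satisfies
\begin{equation}\label{eq:area}
\omega_R(\beta):=\tfrac12\mu(\beta)-(4-R)\,j(\beta)+\delta(\beta)>0 .
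\end{equation}
Moreover $\omega(\beta)=\omega_R(\beta)+(R'-R)j(\beta)$ for every class $\beta$.
\end{lemma}

\begin{proof}
Put $s=s_1+s_2+s_3$. Away from the origin and $P$ we have $\omega=d(s\alpha)$, where $\alpha$ is pulled back from the connection form of the Hopf fibration. Choose $\eps>0$ with $L\subset B^6(R-\eps)$. Choose a smooth function $\rho$ on $[0,R']$ with $\rho'>0$, with $\rho(s)=s$ for $s\le R-\eps$, and with $\rho(s)=s-R'+R$ near $R'$. The form
\[
d(\rho(s)\alpha)=\rho'(s)\,ds\wedge\alpha+\rho(s)\,d\alpha
\]
extends smoothly to $X$ and tames $J_1$. It agrees with $\omega$ near $L$, so $L$ is Lagrangian for it. It gives $\beta_i$ area $a_i$, because this class is represented in $B^6(R-\eps)$, and it gives $\ell$ area $R$. Its area homomorphism is therefore $\omega_R$. Both claims follow.
\end{proof}

\subsection{Cyclic $A_\infty$ structures}\label{subsec:ainf}

Put $H:=H^*(L;\R)$, with unit $\one$ and shifted degree $|x|':=\deg x-1$. Let $\langle-,-\rangle$ be the Poincar\'e pairing, with signs chosen so that
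\[
\langle x,y\rangle=-(-1)^{|x|'|y|'}\langle y,x\rangle .
\]
Fix $E>0$ and form the finite-dimensional commutative algebra
\[
A:=\R[G]\big/\bigl(T^\beta:\ \omega(\beta)\ge E\bigr).
\]
The \emph{support} of an element of $A$ is the set of classes occurring in it. For $b\in H^1$, let $\partial_b$ be the derivation of $A$ given by $\partial_bT^\beta=b(\partial\beta)\,T^\beta$.

Give $L$ the orientation and spin structure coming from its product structure. Fukaya associates to $(L,J)$ a cyclic unital filtered $A_\infty$ structure on $H$, and to a path $\{J_t\}$ a pseudo-isotopy of such structures. We use the canonical models defined by a flat metric on $L$, for which products of harmonic forms are harmonic, and we work modulo energy $E$. The following is the part of the theory that we need. The construction is in \cite{Fu}, with the divisor axiom in \S13 there; see also \cite{Yu} for a treatment of this axiom for pseudo-isotopies and canonical models.

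\begin{thm}[Fukaya]\label{thm:fukaya}
For $k\ge0$ there are operations
\[
\mm^t_k=\sum_{\beta}T^\beta\mm^t_{k,\beta},\qquad \cc^t_k=\sum_{\beta\neq0}T^\beta\cc^t_{k,\beta}\ :\ H^{\otimes k}\to H\otimes A,
\]
extended $A$-multilinearly and depending smoothly on $t\in[0,1]$. The maps $\mm^t_{k,\beta}$ and $\cc^t_{k,\beta}$ have degrees $2-k-\mu(\beta)$ and $1-k-\mu(\beta)$ respectively. They have the following properties, where $\mathfrak o$ stands for either $\mm^t$ or $\cc^t$.
\begin{itemize}
\item \textbf{Classical part:} $\mm^t_{k,0}=0$ for $k\ne2$, and $\mm^t_{2,0}$ is the cup product up to a sign depending on degrees.
\item \textbf{Endpoints:} for $i=0,1$ we have $\mm^i_{k,\beta}=0$ unless $\beta\in G_i$. Suppose that $\mu(\beta)=2$, that $\beta$ is indecomposable in $G_i$, and that its $J_i$-holomorphic disks are regular. Then $\mm^i_{0,\beta}$ is $\one$ times the degree of the boundary evaluation map.
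\item \textbf{Unit:} apart from $\mm^t_{2,0}$, every operation vanishes when one of its inputs is $\one$.
\item \textbf{Cyclic symmetry:}
\[
\langle\mathfrak o_k(x_1,\dots,x_k),x_0\rangle=(-1)^{|x_0|'(|x_1|'+\dots+|x_k|')}\langle\mathfrak o_k(x_0,\dots,x_{k-1}),x_k\rangle .
\]
\item \textbf{Divisor axiom:} for $b\in H^1$ and $x_1,\dots,x_k\in H$,
\[
\sum_{i=0}^k\mathfrak o_{k+1}(x_1,\dots,x_i,b,x_{i+1},\dots,x_k)=\partial_b\,\mathfrak o_k(x_1,\dots,x_k).
\]
\item \textbf{Evolution equation:}
\begin{equation}\label{eq:ode}
\frac{d}{dt}\mm^t_k(x_1,\dots,x_k)=\sum\mm^t(\dots,\cc^t(\dots),\dots)-\sum(-1)^*\cc^t(\dots,\mm^t(\dots),\dots).
\end{equation}
The sums are over all ways of applying the inner operation to a possibly empty block of consecutive inputs, and $*$ is the sum of the shifted degrees of the inputs preceding the block.
\end{itemize}
\end{thm}

At $t=0$ everything is explicit, because $\phi^{-1}$ identifies $(L,J_0)$ with a toric fiber and the standard complex structure. Put $\beta_0:=\ell-\beta_1-\beta_2-\beta_3$. By Cho--Oh \cite{CO}, the monoid $G_0$ is generated by $\beta_0,\dots,\beta_3$. Each of these classes has Maslov index two, its disks are regular, and there is exactly one through each point of $L$. Hence
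\begin{equation}\label{eq:toric}
\mm_0^0=\Bigl(\sum_{i=0}^3\pm T^{\beta_i}\Bigr)\one,\qquad\text{and}\qquad \mu\ge2\ \text{ on }G_0\smallsetminus\{0\}.
\end{equation}

\section{Invariance of periods}\label{sec:periods}

In \S\ref{subsec:WV} we define the potential and the density, and we show that they are transported along a vector field as $t$ varies. In \S\ref{subsec:ct} we deduce what we need about them at $t=1$. We often omit $t$ from the notation.

\subsection{The potential and the density}\label{subsec:WV}

Fix an integral basis $e_1,e_2,e_3$ of $H^1$. We regard $\xi=\sum_i\xi^ie_i\in H^1\otimes A$ as a vector field, and put
\[
\partial_\xi:=\sum_i\xi^i\partial_{e_i},\qquad \dv\xi:=\sum_i\partial_{e_i}\xi^i .
\]

\begin{definition}
Since $\mu$ is even and $\dim L=3$, we can write
\[
\mm_0^t=W_t\one+Q_t,\qquad W_t\in A,\quad Q_t\in H^2\otimes A .
\]
We call $W_t$ the \textbf{potential}. For $x,y,z\in H^1$ put $\tau_t(x,y,z):=\langle\mm_2^t(x,y),z\rangle$, and define the \textbf{density}
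\[
V_t:=\pm\frac16\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,\tau_t(e_{\sigma(1)},e_{\sigma(2)},e_{\sigma(3)})\in A,
\]
with the sign chosen so that the coefficient of $T^0$ is $1$.
\end{definition}

For degree reasons $W_t$ is supported on classes with $\mu=2$, while $Q_t$ and $V_t$ are supported on classes with $\mu=0$. By \eqref{eq:toric} we have $Q_0=0$ and $V_0=1$.

\begin{lemma}\label{lem:xi}
The element $\xi_t:=\cc_0^t$ lies in $H^1\otimes A$. For $b\in H^1$ we have $\cc^t_1(b)=\partial_b\xi_t$. In particular $\cc^t_1$ preserves $H^1\otimes A$, and its trace there is $\dv\xi_t$.
\end{lemma}

\begin{proof}
The formula for $\cc_1(b)$ is the divisor axiom. The degree of $\cc_{0,\beta}$ is $1-\mu(\beta)$, so we only have to exclude components in $H^3$, which have $\mu(\beta)=-2$. By cyclic symmetry and the unit property,
\[
b(\partial\beta)\,\langle\cc_{0,\beta},\one\rangle=\langle\cc_{1,\beta}(b),\one\rangle=\pm\langle\cc_{1,\beta}(\one),b\rangle=0
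\]
for every $b\in H^1$. A class with $\mu(\beta)=-2$ is not a multiple of $\ell$, so $\partial\beta\ne0$. Therefore $\cc_{0,\beta}=0$.
\end{proof}

\begin{lemma}\label{lem:W}
We have $Q_t=0$ and $\dot W=\partial_\xi W$ for all $t$.
\end{lemma}

\begin{proof}
For $k=0$, equation \eqref{eq:ode} reads $\dot\mm_0=\mm_1(\xi)-\cc_1(\mm_0)$. The divisor axiom gives $\mm_1(\xi)=\partial_\xi\mm_0$, and the unit property gives $\cc_1(\mm_0)=\cc_1(Q)$. Thus
\[
\dot\mm_0=\partial_\xi\mm_0-\cc_1(Q).
\]
The $H^2$ component is a homogeneous linear differential equation for $Q$ in a finite-dimensional space. As $Q_0=0$, we get $Q\equiv0$. The $H^0$ component is then the equation for $W$.
\end{proof}

\begin{lemma}\label{lem:V}
We have $\dot V=\partial_\xi V+V\dv\xi$.
\end{lemma}

\begin{proof}
Let $x,y,z\in H^1$. By Lemma~\ref{lem:W} and the divisor axiom, $\mm_0=W\one$ and $\mm_1(x)=(\partial_xW)\one$, and likewise for $y$ and $z$. In \eqref{eq:ode} for $\mm_2(x,y)$, every term in which $\mm_0$ or $\mm_1$ is fed into $\cc$ therefore vanishes. The three terms in which $\xi$ is fed into $\mm_3$ add up to $\partial_\xi\mm_2(x,y)$. We are left with
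\[
\dot\mm_2(x,y)=\partial_\xi\mm_2(x,y)+\mm_2(\cc_1x,y)+\mm_2(x,\cc_1y)+\mm_1(\cc_2(x,y))-\cc_1(\mm_2(x,y)).
\]
Pair this with $z$. The fourth term contributes nothing, since cyclic symmetry gives
\[
\langle\mm_1(\cc_2(x,y)),z\rangle=\langle\mm_1(z),\cc_2(x,y)\rangle=\pm(\partial_zW)\,\langle\cc_2(\one,x),y\rangle=0 .
\]
For the fifth term, $z$ and $\cc_1z$ have shifted degree zero, so
\[
-\langle\cc_1(\mm_2(x,y)),z\rangle=-\langle\cc_1z,\mm_2(x,y)\rangle=\langle\mm_2(x,y),\cc_1z\rangle .
\]
It follows that
\[
\dot\tau(x,y,z)=\partial_\xi\tau(x,y,z)+\tau(\cc_1x,y,z)+\tau(x,\cc_1y,z)+\tau(x,y,\cc_1z).
\]
Now antisymmetrize. An endomorphism of a free module of rank three acts on alternating trilinear forms by its trace, and the trace of $\cc_1$ is $\dv\xi$ by Lemma~\ref{lem:xi}.
\end{proof}

\subsection{Constant terms}\label{subsec:ct}

From now on we assume $E>R'$, so that $T^{\beta_0},\dots,T^{\beta_3}$ are nonzero in $A$. Let $\kappa\in\{\pm1\}$ be the product of the four signs in \eqref{eq:toric}.

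\begin{prop}\label{prop:periods}
The elements $W_1$ and $V_1$ are supported in $G_1$ and have the following properties.
\begin{enumerate}
\item[(i)] If $D\ge1$ and $DR'<E$, the coefficient of $T^{D\ell}$ in $W_1^{4D}V_1$ is
\[
\kappa^D\,\frac{(4D)!}{(D!)^4}.
\]
\item[(ii)] If $\beta$ is in the support of $W_1$ and $j(\beta)=0$, then $\omega_R(\beta)\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
The statement about supports is the endpoint property. By Lemmas~\ref{lem:W} and~\ref{lem:V},
\[
\frac d{dt}\bigl(W^kV\bigr)=\partial_\xi(W^kV)+W^kV\dv\xi=\sum_{i=1}^3\partial_{e_i}\bigl(\xi^iW^kV\bigr).
\]
Since $\partial\ell=0$, the right side has no $T^{D\ell}$ term. The coefficient in (i) can therefore be computed at $t=0$. There $V_0=1$, the classes $\beta_0,\dots,\beta_3$ are linearly independent, and their sum is $\ell$. The multinomial theorem gives (i).

For (ii), let $I\subset A$ be spanned by the monomials $T^\beta$ with $j(\beta)\ge1$ or $\omega(\beta)\ge1$. Both $j$ and $\omega$ are nonnegative on $G$, so $I$ is an ideal and is preserved by $\partial_\xi$. We have $W_0\in I$ because $a_i\geq1$. The equation $\dot W=\partial_\xi W$ gives $W_1\in I$. Finally, $\omega$ and $\omega_R$ agree on classes with $j=0$.
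\end{proof}

\section{Lower bounds}\label{sec:lower}

In \S\ref{subsec:two} we show that the numbers in Proposition~\ref{prop:periods}(i) cannot be produced with two variables. In \S\ref{subsec:obstruction} we prove the necessity of the inequality in Theorem~\ref{thm:main}.

\subsection{Laurent polynomials in two variables}\label{subsec:two}

Let $\CT(F)$ denote the constant term of a Laurent polynomial $F$.

\begin{lemma}\label{lem:two}
There is no $F\in\C[x_1^{\pm1},x_2^{\pm1}]$ such that
\[
\CT(F^{4D})=\frac{(4D)!}{(D!)^4}\quad\text{for all }D\geq0,\qquad \CT(F^k)=0\quad\text{whenever }4\nmid k .
\]
\end{lemma}

\begin{proof}
Suppose that $F$ exists. It is nonconstant, since $\CT(F)=0$ and $\CT(F^4)\neq0$. For large $|\lambda|$ put
\[
f(\lambda):=\frac1{(2\pi i)^2}\int_{|x_1|=|x_2|=1}\frac{1}{\lambda-F}\,\frac{dx_1\,dx_2}{x_1x_2}=\lambda^{-1}h(\lambda^{-4}),
\]
where
\[
h(u)=\sum_{D\ge0}\frac{(4D)!}{(D!)^4}u^D={}_3F_2\bigl(\tfrac14,\tfrac12,\tfrac34;1,1;256u\bigr).
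\]
Let $\mathcal S$ be the local system spanned by the analytic continuations of $f$.

We first describe $\mathcal S$. The hypergeometric equation of $h$ has order three. Its monodromy is irreducible, because no upper parameter differs from a lower one by an integer, and its monodromy at $u=0$ is a single unipotent Jordan block \cite[\S\S2--3]{BH}. Its pullback under the Galois covering $u=\lambda^{-4}$ is semisimple by Clifford's theorem. The pullback is also indecomposable, since its monodromy at $\lambda=\infty$ is still a single Jordan block. Hence $\mathcal S$ is irreducible of rank three, and its monodromy at infinity is a unipotent Jordan block of size three.

On the other hand, put $Y=(\C^*)^2$ and $U_\lambda=F^{-1}(\lambda)$. For $\lambda$ outside a finite set, $U_\lambda$ is a smooth curve and the terms of the Gysin sequence
\[
H_1(U_\lambda;\C)\longrightarrow H_2(Y\smallsetminus U_\lambda;\C)\longrightarrow H_2(Y;\C)
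\]
form local systems. Integration of the two-form above exhibits $\mathcal S$ as a subquotient of the middle one. The last one has rank one, so $\mathcal S$ is a composition factor of $H_1(U_\lambda;\C)$.

Let $\overline U_\lambda$ be the smooth compactification of $U_\lambda$. The kernel of $H_1(U_\lambda)\to H_1(\overline U_\lambda)$ is spanned by loops around the punctures and has finite monodromy. Thus $\mathcal S$ is a composition factor of $H_1(\overline U_\lambda;\C)$. By the monodromy theorem for families of curves \cite{La}, the monodromy $M$ of the latter at infinity satisfies $(M^N-1)^2=0$ for some $N\ge1$. This is incompatible with a Jordan block of size three.
\end{proof}

\subsection{The obstruction}\label{subsec:obstruction}

\begin{prop}\label{prop:lower}
In the situation of \S\ref{subsec:setup} we have $R>3+\min(1,d)$.
\end{prop}

\begin{proof}
The torus $L$ is compact and the ball is open, so $L$ also lies in a slightly smaller ball. It is therefore enough to prove $R\ge3+\min(1,d)$.

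\smallskip\noindent\emph{Step 1: the bound $R\ge3$.}
By Proposition~\ref{prop:periods}(i) with $D=1$, we can write $\ell=\gamma_0+\gamma_1+\dots+\gamma_4$ with $\gamma_0$ in the support of $V_1$ and the other four classes in the support of $W_1$. Since $j(\ell)=1$ and $j\ge0$ on $G$, at least three of $\gamma_1,\dots,\gamma_4$ have $j=0$. Proposition~\ref{prop:periods}(ii) and Lemma~\ref{lem:area} give $R=\omega_R(\ell)\ge3$.

This proves the proposition when $d=0$. For the remaining steps assume $d>0$, so that $\delta$ takes values in $d\Z$, and suppose for contradiction that $R<3+\min(1,d)$.

\smallskip\noindent\emph{Step 2: signs of $\delta$.}
Let $\beta\ne0$ be in the support of $V_1$. Then $\mu(\beta)=0$, and \eqref{eq:area} gives
\[
\delta(\beta)>(4-R)j(\beta)\ge0 .
\]
Now let $\beta$ be in the support of $W_1$, so that $\mu(\beta)=2$. If $j(\beta)=0$, then $\delta(\beta)=\omega_R(\beta)-1\ge0$ by Proposition~\ref{prop:periods}(ii). If $j(\beta)\ge1$, then \eqref{eq:area} gives
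\[
\delta(\beta)>(4-R)j(\beta)-1\ge3-R>-d,
\]
and again $\delta(\beta)\ge0$.

Since $\delta(\ell)=0$, the only terms which contribute to the coefficient of $T^{D\ell}$ in $W_1^{4D}V_1$ are the term $1$ of $V_1$ and the terms of $W_1$ with $\delta=0$.

\smallskip\noindent\emph{Step 3: finiteness.}
Consider the set
\[
S:=\{\beta\in G_1:\ \mu(\beta)=2,\ \delta(\beta)=0\},
\]
which does not depend on $E$. For $\beta\in S$ we have $\omega_R(\beta)=1-(4-R)j(\beta)>0$. As $R<4$, this bounds $j(\beta)$. By Lemma~\ref{lem:area} it also bounds $\omega(\beta)$. Hence $S$ is finite.

\smallskip\noindent\emph{Step 4: a polynomial in two variables.}
The group $\ker\delta\subset H_1(L;\Z)$ is free of rank two. To $n=(n_\beta)\in\C^S$ associate the Laurent polynomial
\[
F_n:=\sum_{\beta\in S}n_\beta\,x^{\partial\beta}\in\C[\ker\delta]\cong\C[x_1^{\pm1},x_2^{\pm1}].
\]
A sum of $k$ elements of $S$ has Maslov index $2k$. It has zero boundary exactly when it equals $D\ell$ for some $D$, and then $k=4D$. Thus $\CT(F_n^k)=0$ whenever $4\nmid k$.

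Take $n_\beta$ to be the coefficient of $T^\beta$ in $W_1$. Step 2 and Proposition~\ref{prop:periods}(i) give
\begin{equation}\label{eq:ct}
\CT(F_n^{4D})=\kappa^D\frac{(4D)!}{(D!)^4}
\end{equation}
for all $D<E/R'$. The point $n$ may depend on $E$. However, \eqref{eq:ct} is a fixed sequence of polynomial equations on the finite-dimensional space $\C^S$, and by taking $E$ large we see that any finitely many of them have a common solution. By the Hilbert basis theorem they all have a common solution. Multiplying the corresponding $F_n$ by a fourth root of $\kappa$ contradicts Lemma~\ref{lem:two}.
\end{proof}

\section{Constructing the embeddings}\label{sec:upper}

It remains to show that the bound is attained. In \S\ref{subsec:known} we recall the known results that we use. In \S\ref{subsec:susp} we study a suspension construction, and in \S\ref{subsec:finish} we complete the proof of Theorem~\ref{thm:main}. We write $K\simeq K'$ if the two tori are Hamiltonian isotopic.

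\subsection{Product tori}\label{subsec:known}

\begin{thm}[Chekanov \cite{Ch}; see also \cite{CS}]\label{thm:chek}
Two product tori in $\C^n$ are Hamiltonian isotopic if and only if they have the same minimal area $a$, the same number of factors of area $a$, and the same group $\Gamma=\sum_i\Z(a_i-a)$.
\end{thm}

\begin{thm}[\cite{HO,HZ1}]\label{thm:4d}
Let $x\ge1$ and $\eps>0$. The torus $T(1,x)\subset\C^2$ is Hamiltonian isotopic to a torus in the ball $\{s_1+s_2<3+\eps\}$. It is also Hamiltonian isotopic to a torus in the ellipsoid $\{2s_1+s_2<4+\eps\}$.
\end{thm}

\subsection{Suspension}\label{subsec:susp}

The following construction is due to Chekanov \cite{Ch}, and the conjugation trick in Lemma~\ref{lem:susp} is the one behind Theorem~\ref{thm:chek}.

Let $S^1=\R/\Z$. The cotangent lift of $(\theta,r)\mapsto e^r(\cos2\pi\theta,\sin2\pi\theta)$ is a symplectic embedding
\[
\Psi:T^*S^1\times T^*\R\longrightarrow T^*\R^2=\C^2 .
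\]
Its image is the complement of the cotangent fiber over the origin. Let $p$ be the momentum coordinate on $T^*S^1$. Rotation of $\R^2$ induces a unitary circle action with weights $\pm1$. After a unitary change of coordinates on $\C^2$, we therefore have
\[
p=(s_2-s_1)\circ\Psi .
\]
Identify $T^*\R$ with $\C$. For a Lagrangian torus $K\subset\C\times\C$ and $c\in\R$, put
\[
\Theta_c(K):=(\Psi\times\mathrm{id})\bigl(\{p=c\}\times K\bigr)\subset\C^3 .
\]
A Hamiltonian isotopy of a torus in $T^*S^1\times\C^2$ can be cut off and pushed forward by $\Psi\times\mathrm{id}$. In particular $K\simeq K'$ implies $\Theta_c(K)\simeq\Theta_c(K')$.

\begin{lemma}\label{lem:susp}
For $d>0$ we have $\Theta_0\bigl(T(1,1+d)\bigr)\simeq T(1+d,1+2d,1)$.
\end{lemma}

\begin{proof}
Use coordinates $(\theta,p,w,z)$ on $T^*S^1\times\C^2$, and let $[c,u,v]$ denote the torus
\[
\{p=c,\ \pi|w|^2=u,\ \pi|z|^2=v\}.
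\]
A path of unitary maps of $\C^2$ shows that $[c,u,v]\simeq[c,v,u]$. For the appropriate sign, the map
\[
\chi(\theta,p,w,z)=(\theta,\ p+\pi|z|^2,\ w,\ e^{\pm2\pi i\theta}z)
\]
is a symplectomorphism, and it takes $[c,u,v]$ to $[c+v,u,v]$. Conjugating the previous isotopy by $\chi$ gives
\[
[0,1,1+d]=\chi^{-1}[1+d,1,1+d]\simeq\chi^{-1}[1+d,1+d,1]=[d,1+d,1].
\]
Hence $\Theta_0(T(1,1+d))\simeq\Theta_d(T(1+d,1))$.

The circle acts freely on the level set $\{s_2-s_1=d\}\subset\C^2$. The quotient is a symplectic plane in which $\{s_1\le u\}$ is a disk of area $u$. The first two coordinates of $\Theta_d(T(1+d,1))$ form the preimage of an embedded circle in this plane enclosing area $1+d$. That circle is Hamiltonian isotopic to $\{s_1=1+d\}$. Lifting the isotopy takes the preimage to $T(1+d,1+2d)$.
\end{proof}

\begin{lemma}\label{lem:size}
If $K\subset\{2\pi|w|^2+\pi|z|^2<C\}$ is a Lagrangian torus and $\eps>0$, then $\Theta_0(K)$ is Hamiltonian isotopic to a torus in $B^6(C+2\eps)$.
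\end{lemma}

\begin{proof}
On the quotient of $\{s_1=s_2>0\}$ by the circle action, the functions $s=s_1=s_2$ and $\varphi=\frac1{2\pi}\arg(z_1z_2)$ are action-angle coordinates. The fiber omitted by $\Psi$ projects to a ray on which $\varphi$ is constant. So the restriction of $\Psi$ to $\{p=0\}$ identifies $T^*\R$ symplectically with a half-strip $(0,\infty)_s\times(0,1)_\varphi$.

There is an area-preserving embedding $\sigma$ of the disk $\{\pi|w|^2\le C\}$ into this half-strip with
\[
s(\sigma(w))\le\pi|w|^2+\eps .
\]
It is obtained by sending concentric circles to nested rounded rectangles; see \cite[\S3.1]{Sch}. As an embedding of a disk into $T^*\R=\C$, it extends to a Hamiltonian diffeomorphism. Then $\Theta_0(K)\simeq\Theta_0((\sigma\times\mathrm{id})K)$, and on the latter torus
\[
s_1+s_2+s_3\le2\pi|w|^2+2\eps+\pi|z|^2<C+2\eps.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}\label{subsec:finish}

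\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale so that $a=1$. Necessity is Proposition~\ref{prop:lower}. For sufficiency, let $R>3+\min(1,d)$ and write $T=T(a_1,a_2,a_3)$. There are four cases.
\begin{enumerate}
\item[(i)] \emph{$\Gamma=0$.} Then $T=T(1,1,1)\subset B^6(R)$.

\item[(ii)] \emph{$\Gamma$ is dense.} Exactly one factor has area $1$. The Euclidean algorithm gives bases $\eps_1,\eps_2>0$ of $\Gamma$ with both elements arbitrarily small. By Theorem~\ref{thm:chek} we have $T\simeq T(1,1+\eps_1,1+\eps_2)$, which lies in $B^6(R)$ once $\eps_1+\eps_2<R-3$.

\item[(iii)] \emph{$d>0$ and two factors have area $1$.} Then $T\simeq T(1,1+d)\times T(1)$. This torus lies in $B^6(R)$ if $R>3+d$. If $R>4$, apply the first part of Theorem~\ref{thm:4d} to the factor $T(1,1+d)$.

\item[(iv)] \emph{$d>0$ and one factor has area $1$.} By Theorem~\ref{thm:chek} and Lemma~\ref{lem:susp},
\[
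T\simeq T(1+d,1+2d,1)\simeq\Theta_0\bigl(T(1,1+d)\bigr).
\]
If $R>3+d$, apply Lemma~\ref{lem:size} to $K=T(1,1+d)$, on which $2\pi|w|^2+\pi|z|^2=3+d$. If $R>4$, apply it to the torus provided by the second part of Theorem~\ref{thm:4d}.\qedhere
\end{enumerate}
\end{proof}

\end{document}
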